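\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hs}{\mathcal H}
\newcommand{\M}{\mathrm M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Subspaces of arbitrary codimension]{Maximal averages and singular integrals along subspaces of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
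We bound maximal averages and maximal singular integrals along a finite set of $d$-dimensional subspaces of $\R^n$ on the critical space $L^{k+1}(\R^n)$, in every codimension $k=n-d$. The subspaces are not thickened, and all radii are allowed. For $N$ subspaces the norm is polylogarithmic in $N$ unless many of them lie close to one hyperplane, closeness being measured against their mutual distances. This extends a theorem of Katz, in whose setting the exception cannot occur. For generic sets the maximal average has norm $O(\log N)$, which is optimal. For ergodic averages along entire subspaces we obtain an $L^{k+1}$ bound for arbitrary sets, with no loss. We also show that the uniform band-limited estimate known in codimension one fails in all higher codimensions, and we prove a logarithmic substitute.
\end{abstract}

\maketitle

\section{Introduction}

Let $1\le d<n$ and write $k=n-d$. For $\sigma\in\Gr(d,n)$ let $\Pi_\sigma$ be the orthogonal projection onto $\sigma$, and set $\dist(\sigma,\tau)=\|\Pi_\sigma-\Pi_\tau\|$. Let $B(r)$ be the ball of radius $r$ about the origin. The averages along $\sigma$, and their maximal operator over a set $\Sigma\subset\Gr(d,n)$, are
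\[
A_{\sigma,r}f(x)=\frac1{|\sigma\cap B(r)|}\int_{\sigma\cap B(r)}f(x+t)\dd t,\qquad
\M_\Sigma f=\sup_{\sigma\in\Sigma}\sup_{r>0}A_{\sigma,r}|f|.
\]
A function $m$ on $\sigma$ is called a \emph{normalized multiplier} if $|\partial^\beta m(\eta)|\le|\eta|^{-|\beta|}$ for all $|\beta|\le d+2+\frac{d(d-1)}2$. Let $T_{\sigma,m}$ be the operator on $\R^n$ with symbol $m(\Pi_\sigma\xi)$. Given a family $\mathbf m=(m_\sigma)_{\sigma\in\Sigma}$ of normalized multipliers, with no regularity in $\sigma$, put
\[
T^\star_{\Sigma,\mathbf m}f=\sup_{\sigma\in\Sigma}\ \sup_{Q\in\mathrm{SO}(\sigma)}|T_{\sigma,m_\sigma\circ Q}f|.
\]

In codimension one the critical space for these operators is $L^2$. Bakas, Di Plinio, Parissis and Roncal \cite{BDPR} proved there a uniform estimate on band-limited functions, for families $\mathbf m$ with a log-H\"older dependence on $\sigma$. They deduced the sharp bound $\log N$ for sets of $N$ subspaces and a differentiation theorem in $B^0_{p,1}$, and they left the case $k\ge2$ open. In that case the critical exponent is $k+1$, and one expects bounds that are polylogarithmic in $N$ for $p\geq k+1$; see also \cite{DPsub,DPsurvey}.

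This expectation contains the Nikodym maximal conjecture, but asks for more in three respects. The radii are unrestricted, the subspaces may cluster on arbitrarily many scales, and the sets over which one averages have no thickness. The present article overcomes the first two difficulties and reduces the third to a single geometric obstruction, measured by the following quantities. For finite $\Sigma$ and $0<\kappa\le\frac13$, let
\[
\omega_\Sigma(\kappa)=\max_{|\xi|=1}\#\{\sigma\in\Sigma:\ |\Pi_\sigma\xi|\le\kappa\}.
\]
This counts subspaces that lie $\kappa$-close to a common hyperplane $\xi^\perp$. Its scale-free version $\omega^*_\Sigma(\kappa)$ is the largest cardinality of a set $\Sigma'\subset\Sigma$ for which some unit vector $\xi$ satisfies
\begin{equation}\label{e:relative}
|\Pi_\sigma\xi|\le\kappa\dist(\sigma,\sigma')\qquad\text{for all distinct }\sigma,\sigma'\in\Sigma'.
\end{equation}
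Clearly $1\le\omega^*_\Sigma\le\omega_\Sigma$. A tight cluster of subspaces makes $\omega_\Sigma$ large, but need not make $\omega^*_\Sigma$ large. Our main result follows. Implicit constants depend only on $n$ and $p$ unless stated otherwise.

\begin{theorem}\label{t:main}
Let $\Sigma\subset\Gr(d,n)$ have $N\ge2$ elements. For $k+1\le p<\infty$ and $0<\kappa\le\frac13$,
\begin{align}
\|\M_\Sigma\|_{L^p(\R^n)}&\lesssim(\log N)^3\,\log(1/\kappa)\ \omega^*_\Sigma(\kappa)^{1/p},\label{e:mainA}\\
\|\M_\Sigma\|_{L^p(\R^n)}&\lesssim\big(\log(1/\kappa)\big)^{(k+1)/p}+\omega_\Sigma(\kappa)^{1/p}.\label{e:mainB}
\end{align}
The operator $T^\star_{\Sigma,\mathbf m}$ obeys the same bounds multiplied by $\log N$.
\end{theorem}

\begin{remark}
If $k=1$ then $|\Pi_\sigma\xi|=\dist(\sigma,\xi^\perp)$, so $\omega^*_\Sigma(\frac13)=1$ for every $\Sigma$ by the triangle inequality. Up to the power of the logarithm, \eqref{e:mainA} therefore contains the theorem of Katz \cite{Katz} on arbitrary directions in the plane. In any codimension it gives the bound $O_\eps(N^\eps)$ for every $\eps>0$, provided that $\omega^*_\Sigma(\kappa)=N^{o(1)}$ for some $\kappa=\exp(-N^{o(1)})$.
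\end{remark}

For generic sets, \eqref{e:mainB} identifies the exact order of growth at the critical exponent.

\begin{corollary}\label{c:generic}
Let $\#\Sigma=N\ge2$.
\begin{enumerate}
\item[(i)] If $\omega_\Sigma(N^{-a})\le a$ for some $a\ge2$, then
\[
\|\M_\Sigma\|_{L^{k+1}}\lesssim_a\log N,\qquad\|T^\star_{\Sigma,\mathbf m}\|_{L^{k+1}}\lesssim_a(\log N)^2.
\]
\item[(ii)] Let $b\ge0$. Start from any $N$ subspaces and replace each of them, independently, by a uniformly random subspace within distance $N^{-b}$. With probability $1-O(1/N)$ the resulting set satisfies the hypothesis of \textup{(i)}, with $a=a(n,b)$.
\item[(iii)] If $\Sigma$ is $\delta$-dense in $\Gr(d,n)$, then $\|\M_\Sigma\|_{L^{k+1}}\gtrsim\log(1/\delta)$, and $\|\M_\Sigma\|_{L^p}\gtrsim\delta^{1-(k+1)/p}$ for $1\le p<k+1$.
\end{enumerate}
\end{corollary}

In particular, a small random perturbation of any $\delta$-net has $\|\M_\Sigma\|_{L^{k+1}}\simeq\log N$ with high probability. For $n=2$ this order of growth goes back to Str\"omberg \cite{Str}.

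When the averages extend over entire subspaces, no hypothesis on $\Sigma$ is needed and the logarithm disappears. For a measurable, measure-preserving action of $\R^n$ on a probability space $X$, let $\E_\sigma$ be the conditional expectation onto the sets invariant under $\sigma$.

\begin{theorem}\label{t:ergodic}
For every such action, every countable $\Sigma\subset\Gr(d,n)$ and $k+1\le p\le\infty$,
\[
\Big\|\sup_{\sigma\in\Sigma}|\E_\sigma f|\Big\|_{L^p(X)}\lesssim\|f\|_{L^p(X)}.
\]
\end{theorem}

For example, the supremum of the averages of $f$ over all closed geodesics through a point of the torus $\mathbb T^n$ defines a bounded operator on $L^n(\mathbb T^n)$. This may be compared with the maximal theorems over finite fields in \cite{EOT}.

The last result describes what becomes of the band-limited estimate and the differentiation theorem of \cite{BDPR}. Let $(P_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition.

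\begin{theorem}\label{t:band}
\begin{enumerate}
\item[(i)] Let $k\ge2$ and $p<\infty$. The inequality $\|\sup_{\sigma\in\Gr(d,n)}|T_{\sigma,m}f|\|_{L^{p,\infty}}\le C\|f\|_{L^p}$ cannot hold with one constant $C$ for all normalized radial $m$ and all $f$ with $\widehat f$ supported in $\{1<|\xi|<\frac32\}$.
\item[(ii)] Let $\Lambda\ge2$ and $k+1\le p\le\infty$. If $\widehat f$ is supported in $B(2)$, then
\[
\Big\|\sup_{\sigma\in\Gr(d,n)}\sup_m|T_{\sigma,m}f|\Big\|_{L^p}\lesssim\log\Lambda\,\|f\|_{L^p},
\]
where $m$ runs over all normalized multipliers vanishing on $B(1/\Lambda)$.
\item[(iii)] Let $k+1\le p<\infty$, and let $f=\sum_jP_jf$ satisfy $\sum_j(1+j)^{(k+1)/p}\|P_jf\|_{L^p}<\infty$. Then $A_{\sigma(x),r}f(x)\to f(x)$ as $r\to0$ for almost every $x$, for every measurable field $\sigma:\R^n\to\Gr(d,n)$.
\end{enumerate}
\end{theorem}

These results fall short of the full conjecture. Theorem \ref{t:main} gives only a power bound for sets with very many subspaces in one hyperplane, such as the directions of a lattice net. We also do not address the conjectures of Zygmund and Stein on Lipschitz fields in codimension $k\ge2$.

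The proofs rest on an inequality for tubes, Proposition \ref{p:line}, in which the \emph{sum} of the Nikodym averages over $\log\Lambda$ scales costs only a factor $\log\Lambda$. We claim no priority for the Nikodym conjecture itself. Its three-dimensional case follows from \cite{OAIkak}, which builds on Wang and Zahl \cite{WZ}. It is also a standard consequence of the local smoothing conjecture, whose proof by OpenAI is discussed in \cite{Wang}. That proof takes its potentials from a quaternionic Monge--Amp\`ere equation, as reported in \cite{MZ}, so the use of this equation in problems of Kakeya type originates there. We prove the inequality we need in full, because the exact power of the logarithm is essential to Corollary \ref{c:generic} and Theorem \ref{t:ergodic}. The scheme parallels Dvir's polynomial method \cite{Dvir}, with a plurisubharmonic function in place of the polynomial.

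To pass from tubes to $\M_\Sigma$ we extend the inequality to a two-parameter family of planks. We then split each average at the scales where the distribution of $\Sigma$ around the given subspace has a wide gap. Between consecutive gaps the plank estimate applies, and at a gap the relevant frequency cones have overlap at most $\omega^*_\Sigma$. The separation of an average into a low-frequency part and a part supported in a cone is a familiar device, used for instance in \cite{NSW,Kim,DPsub}.

We close with a short account of earlier work; \cite{DPsurvey} has much more. In the plane, logarithmic bounds are due to C\'ordoba \cite{Cor} and Str\"omberg \cite{Str} for equispaced directions and to Katz \cite{Katz} for arbitrary ones. Singular integrals along $N$ planar directions were treated by Demeter \cite{Dem} and by Demeter and Di Plinio \cite{DDP}, using the band-limited theorem of Lacey and Li \cite{LL}. Stein's conjecture in the plane has recently been proved in \cite{OAIstein}. For $k\ge2$, lacunary sets of directions give bounded maximal averages \cite{NSW,PR}. For general sets the published cardinality bounds concern $L^2$, where the growth is a power of $N$; see \cite{DPalg,Kim,KP,DPsub,DPcurves}. We know of no published subpolynomial bound for $\M_\Sigma$ at the critical exponent when $k\ge2$ and $\Sigma$ is a $\delta$-net.

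\subsection*{Structure of the paper}
Section \ref{s:prelim} collects the facts on quaternionic plurisubharmonic functions that are used in Section \ref{s:nikodym} to prove the inequality for tubes. Section \ref{s:planks} extends that inequality to all radii and to planks. Theorem \ref{t:main} and Corollary \ref{c:generic} are proved in Section \ref{s:finite}. Section \ref{s:compl} contains the proofs of Theorems \ref{t:ergodic} and \ref{t:band}.

\section{Quaternionic preliminaries}\label{s:prelim}

Here and in Subsection \ref{ss:lines} the integer $\ell\ge2$ is fixed, and constants may depend on it. We write a point of $\HH^\ell$ as $q=(a,z)$, where $q_i=a_i+z_i\mathbf j$ and $a,z\in\C^\ell$.

\subsection{The quaternionic Hessian}
For a real quadratic form $E$ on $\HH^\ell=\R^{4\ell}$, put
\[
E^\flat(b)=E(b)+E(b\mathbf i)+E(b\mathbf j)+E(b\mathbf k).
\]
This form is given by a self-adjoint quaternionic matrix, which has $\ell$ real eigenvalues. Their product is the Moore determinant $\det E^\flat$. It is a homogeneous polynomial of degree $\ell$, and $D$ denotes its polarization. If $E$ has real rank less than $\ell$, then $E^\flat$ has a nontrivial kernel, and so $\det E^\flat=0$.

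For a smooth real function $u$ let $\Hs u=(\nabla^2u)^\flat$. Thus $\Hs u(q)(b)$ is the Laplacian of $\HH\ni\tau\mapsto u(q+b\tau)$ at $\tau=0$. One calls $u$ \emph{plurisubharmonic} if $\Hs u\ge0$. If $u$ depends on $q_i$ only, then $\Hs u(b)=|b_i|^2\Delta u$.

We use three facts due to Alesker, the first two from \cite{Al1} and the third from \cite{Al2}. His conventions agree with ours up to conjugation of the variables.
\begin{enumerate}
\item[(H1)] $D(E_1,\dots,E_\ell)\ge0$ whenever all $E_i\ge0$. In particular, $0\le E_1\le E_2$ implies $\det E_1\le\det E_2$.
\item[(H2)] If $u_0,\dots,u_\ell$ are smooth on an open set and $u_0$ has compact support in it, then
\[
\int u_0\,D(\Hs u_1,\Hs u_2,\dots,\Hs u_\ell)=\int u_1\,D(\Hs u_0,\Hs u_2,\dots,\Hs u_\ell).
\]
\item[(H3)] If $B\subset\HH^\ell$ is a ball and $F\in C^\infty(\overline B)$ is strictly positive, there is a plurisubharmonic $u\in C^\infty(\overline B)$ with $\det\Hs u=F$ in $B$ and $u=0$ on $\partial B$.
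\end{enumerate}
Taking $u_1=1$ in (H2) shows that $\int_B\det\Hs u$ does not change when $u$ is modified on a compact subset of $B$.

The next lemma is the quaternionic form of an inequality of B\l ocki \cite{Bl}, with his proof.

\begin{lemma}\label{l:blocki}
Let $u,w\in C^\infty(\overline B)$ be plurisubharmonic, with $u=0$ on $\partial B$ and $-K\le w\le0$. Then
\[
\int_B(-u)^\ell\det\Hs w\le\ell!\,K^\ell\int_B\det\Hs u.
\]
\end{lemma}

\begin{proof}
By the maximum principle $u\le0$. Let $\theta_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-2\eps]$ and to $0$ on $[-\eps,\infty)$. Put $\theta_j(s)=j\int_s^0\theta_{j-1}$. For $j\ge1$ the function $\theta_j$ is convex, so
\[
\Hs(\theta_j(u))\ge-j\,\theta_{j-1}(u)\,\Hs u,
\]
and $\theta_j(u)$ has compact support in $B$.

Let $I_j$ be the integral of $\theta_j(u)$ against $D$ evaluated at $j$ copies of $\Hs w$ and $\ell-j$ copies of $\Hs u$. Use (H2) to exchange $\theta_j(u)$ with one copy of $w$. Then (H1) and $-K\le w\le0$ give $I_j\le jKI_{j-1}$. Hence $I_\ell\le\ell!\,K^\ell\int_B\det\Hs u$, and we let $\eps\to0$.
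\end{proof}

\subsection{A model potential}
We need a function that is very negative near a piece of $\C^\ell\times\{0\}$ and yet has bounded Monge--Amp\`ere mass.

\begin{lemma}\label{l:model}
For $0<\eps\le\frac14$ there is a smooth negative plurisubharmonic function $G$ on $\HH^\ell$ with the following properties. The constants $c,C,R>0$ do not depend on $\eps$.
\begin{enumerate}
\item[(i)] $G(a,z)\le-c\log(1/\eps)$ if $|a_i|\le1$ and $|z_i|\le\eps$ for all $i$.
\item[(ii)] $G(q)\ge-C|q|^{-2}$ for $|q|\ge R$.
\item[(iii)] $\int_{\HH^\ell}\det\Hs G\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth probability density $\psi$ on $\C$, supported in $\{|a|\le3\}$ and positive on $\{|a|\le2\}$. On $\HH$ let
\[
U=-|\cdot|^{-2}*\big(\psi(a)\,\eps^{-2}\psi(z/\eps)\big).
\]
Then $U$ is smooth and subharmonic, it is harmonic for $|q|>5$, and $U(q)\le-(|q|+5)^{-2}$. For $|q|\ge10$ we have $U(q)\ge-4|q|^{-2}$, and the derivatives of $U$ are bounded there uniformly in $\eps$. For $|a|\le1$ and $|z|\le\eps$,
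\[
-U(a,z)\gtrsim\int_{|a'-a|\le1}\frac{\dd a'}{|a-a'|^2+16\eps^2}\gtrsim\log(1/\eps).
\]

Let $\lambda_1,\dots,\lambda_\ell$ be independent random variables with a smooth density supported in $[1,2]$. Define $\Psi(y)=\E\max_i\lambda_iy_i$ for $y\in(-\infty,0)^\ell$. This function is smooth, convex, nondecreasing and homogeneous of degree one. It satisfies $2\max_iy_i\le\Psi(y)\le\max_iy_i$, and it does not depend on $y_i$ in the region $y_i<2\max_jy_j$. Set
\[
G(q)=\Psi(U(q_1),\dots,U(q_\ell)).
\]
Then $G$ is plurisubharmonic, and (i) holds.

Let $R=50\sqrt\ell$ and $|q|\ge R$. Some coordinate has modulus at least $|q|/\sqrt\ell$, so $\max_jU(q_j)\ge-4\ell|q|^{-2}$. This gives (ii). If $|q_i|\le10$, then $U(q_i)\le-\frac1{225}<2\max_jU(q_j)$, so $G$ is independent of $q_i$ near $q$. Thus only variables in which $U$ is harmonic are involved, and
\[
\Hs G=\Big(\sum_{i,j}\partial_i\partial_j\Psi\ \mathrm dU(q_i)\,\mathrm dU(q_j)\Big)^\flat .
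\]
By homogeneity $\nabla^2\Psi$ has rank less than $\ell$. Hence $\det\Hs G=0$ for $|q|\ge R$.

The same observation shows that $G$ is bounded in $C^2$ on $\{R\le|q|\le3R\}$, uniformly in $\eps$. Let $\zeta$ be a fixed smooth function that vanishes on $B(R)$ and equals $1$ outside $B(2R)$. Then
\[
\int_{\HH^\ell}\det\Hs G=\int_{B(3R)}\det\Hs G=\int_{B(3R)}\det\Hs(\zeta G)\lesssim1.\qedhere
\]
\end{proof}

\subsection{Subharmonic functions near a plane}
Write $\tau=(\alpha,\zeta)\in\C^2=\HH$. For $0<\rho\le\frac12$ let $\nu_\rho$ be the measure with density $\rho^{-2}(|\alpha|^2+\rho^2)^{-1}$ on $\{|\alpha|\le1,\ |\zeta|\le\rho/2\}$. Its total mass is comparable to $\log(1/\rho)$.

\begin{lemma}\label{l:plane}
If $w\le0$ is smooth and subharmonic on the closed ball $\overline{B(4)}\subset\HH$, then
\[
\int(-w)\dd\nu_\rho\lesssim\log(1/\rho)\,(-w(0)).
\]
\end{lemma}

\begin{proof}
By the Riesz representation, $-w$ is a nonnegative harmonic function plus a positive superposition of Green functions $\Gamma(\cdot,y)$ of $B(4)$. Harnack's inequality handles the harmonic part and the poles with $|y|\ge3$. For $|y|<3$ we have $\Gamma(\tau,y)\lesssim|\tau-y|^{-2}$ and $\Gamma(0,y)\gtrsim|y|^{-2}$. So it suffices to show that
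\[
\int|\tau-y|^{-2}\dd\nu_\rho(\tau)\lesssim|y|^{-2}\log(1/\rho).
\]
On $\{|\tau-y|\ge|y|/2\}$ this follows from the bound on the total mass. On the complement, $|\alpha|^2+\rho^2\ge|\tau|^2\ge|y|^2/4$. Writing $y=(\alpha_0,\zeta_0)$ and integrating first in $\alpha$, that contribution is
\[
\lesssim|y|^{-2}\rho^{-2}\int_{|\zeta|\le\rho/2}\log\big(1+16|\zeta-\zeta_0|^{-2}\big)\dd\zeta\lesssim|y|^{-2}\log(1/\rho).\qedhere
\]
\end{proof}

\section{A logarithmic Nikodym inequality}\label{s:nikodym}

\subsection{Lines}\label{ss:lines}
Call a continuous function $g\ge0$ \emph{slowly varying} if $g(x)\le C_0\,g(y)$ whenever $|x-y|\le1$. Constants may depend on $C_0$.

\begin{proposition}\label{p:line}
Let $g$ be slowly varying on $\R^\ell$ and let $\Lambda\ge2$. Then
\[
\Big\|\sup_{|v|=1}\int_{-\Lambda}^{\Lambda}g(\cdot+tv)\frac{\dd t}{1+|t|}\Big\|_{L^\ell(\R^\ell)}\lesssim\log\Lambda\,\|g\|_{L^\ell(\R^\ell)}.
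\]
\end{proposition}

\begin{proof}
For bounded $\Lambda$ this follows from slow variation, so assume that $\delta=1/(2\Lambda)$ is small. Put $h(x)=g(x/\delta)$ and
\[
Lh(x)=\sup_{|v|=1}\int_{-1/2}^{1/2}\frac{h(x+tv)}{\delta+|t|}\dd t.
\]
After summing over translates, it is enough to prove
\begin{equation}\label{e:local}
\int_{|x|\le1/2}(Lh)^\ell\lesssim\big(\log(1/\delta)\big)^\ell\int_{|x|\le3}h^\ell.
\end{equation}
Let $\rho=\delta^2$ and $B=B(10)\subset\HH^\ell$.

\emph{Step 1: a potential for $h$.} Consider the cubes $Q\subset\C^\ell$ of a grid of side $\delta$ that meet $\{|a|\le2\}$. Let $c_Q$ be the center of $Q$, and let $h_Q=\sup_{a\in Q}h(\operatorname{Re}a)$. Take $G$ from Lemma \ref{l:model} with $\eps=\delta$, and set
\[
u_Q(q)=h_Q\,G\big(\delta^{-1}(q-(c_Q,0))\big).
\]
Then $\int\det\Hs u_Q\lesssim h_Q^\ell\delta^{2\ell}$, and $u_Q\ge-Ch_Q\delta^2$ on $\partial B$.

Given $\eta>0$, use (H3) to solve
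\[
\det\Hs u=\eta+\sum_Q\det\Hs u_Q\ \text{ in }B,\qquad u=0\ \text{ on }\partial B.
\]
By slow variation,
\begin{equation}\label{e:mass}
\int_B\det\Hs u\lesssim\eta+\int_{|x|\le3}h^\ell.
\end{equation}
At an interior maximum of $u-u_Q$ we would have $0\le\Hs u\le\Hs u_Q$. By (H1) this contradicts $\det\Hs u>\det\Hs u_Q$. Hence $u\le u_Q+Ch_Q\delta^2$ in $B$, and Lemma \ref{l:model}(i) yields
\begin{equation}\label{e:deep}
-u(a,z)\gtrsim h(\operatorname{Re}a)\log(1/\delta)\qquad\text{for }|a|\le2,\ \max_i|z_i|\le\rho.
\end{equation}

\emph{Step 2: propagation along lines.} Let $q=(a,z)$ with $|a|\le1$ and $\max_i|z_i|\le\rho/2$, and write $x=\operatorname{Re}a$. For a real unit vector $v$, the function
\[
\tau=(\alpha,\zeta)\mapsto u(q+v\tau)=u(a+\alpha v,\,z+\zeta v)
\]
is subharmonic and nonpositive for $|\tau|\le4$. Estimate \eqref{e:deep} applies to it on the support of $\nu_\rho$. Since $\log(1/\rho)=2\log(1/\delta)$, Lemma \ref{l:plane} gives
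\[
\int_{|\alpha|\le1}\frac{h(x+v\operatorname{Re}\alpha)}{|\alpha|^2+\rho^2}\dd\alpha\lesssim-u(q).
\]
Integrating out $\operatorname{Im}\alpha$ and taking the supremum in $v$, we obtain
\begin{equation}\label{e:pointwise}
Lh(x)\lesssim-u(q).
\end{equation}

\emph{Step 3: integration.} The function $w(a,z)=\frac12\sum_i\log\big((|z_i|^2+\rho^2)/101\big)$ is plurisubharmonic, with $-C\log(1/\delta)\le w\le0$ on $B$. Its quaternionic Hessian is diagonal, with entries $2\rho^2(|z_i|^2+\rho^2)^{-2}$. So $\det\Hs w\gtrsim\rho^{-2\ell}$ where $\max_i|z_i|\le\rho/2$.

Average the $\ell$-th power of \eqref{e:pointwise} over these $z$ and over $|\operatorname{Im}a|\le\frac12$. With Lemma \ref{l:blocki} this gives
\[
\int_{|x|\le1/2}(Lh)^\ell\lesssim\int_B(-u)^\ell\det\Hs w\lesssim\big(\log(1/\delta)\big)^\ell\int_B\det\Hs u.
\]
Now \eqref{e:local} follows from \eqref{e:mass} on letting $\eta\to0$.
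\end{proof}

\subsection{Subspaces}
Let $\chi$ be the probability density proportional to $(1+|x|)^{-n-1}$ on $\R^n$. A subscript on a kernel denotes $L^1$-normalized dilation, so that $\chi_w=w^{-n}\chi(\cdot/w)$. The function $\chi*|f|$ is slowly varying. Define
\[
\mathcal N_\Lambda f(x)=\sup_{\sigma\in\Gr(d,n)}\int_\sigma\frac{(\chi*|f|)(x+t)}{(1+|t|)^d\,(1+|t|/\Lambda)}\dd t.
\]

\begin{proposition}\label{p:sub}
For $\Lambda\ge2$ and $k+1\le p\le\infty$ we have $\|\mathcal N_\Lambda\|_{L^p(\R^n)}\lesssim\log\Lambda$.
\end{proposition}

\begin{proof}
The case $p=\infty$ is clear, so by interpolation we may take $p=k+1$. Put $g=\chi*|f|$. For $W\in\Gr(k+1,n)$, let $L^Wg$ be the maximal function of Proposition \ref{p:line}, formed with unit vectors $v\in W$. Applying that proposition on each coset of $W$ gives $\|L^Wg\|_{k+1}\lesssim\log\Lambda\,\|f\|_{k+1}$.

Fix $\sigma$ and let $W$ be uniformly random. Almost surely $W\cap\sigma$ is a line. Its law is invariant under the orthogonal group of $\sigma$, and is therefore uniform. By polar coordinates,
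\[
\int_{\sigma\cap B(\Lambda)}\frac{g(x+t)}{(1+|t|)^d}\dd t\lesssim\int_{\Gr(k+1,n)}L^Wg(x)\dd W.
\]
The right side does not depend on $\sigma$, and Minkowski's inequality bounds its norm by $C\log\Lambda\,\|f\|_{k+1}$. Finally, $(1+|t|/\Lambda)^{-1}\lesssim\sum_{i\ge0}2^{-i}\ind_{B(2^i\Lambda)}(t)$, and $\sum_i2^{-i}\log(2^i\Lambda)\lesssim\log\Lambda$.
\end{proof}

\section{All radii and planks}\label{s:planks}

We write $\M$ for the Hardy--Littlewood maximal operator. In any dimension, $\gamma$ denotes a fixed nonnegative radial Schwartz function with $\gamma\ge1$ on $B(1)$ and $\widehat\gamma$ supported in $B(1)$. Let $\widetilde A_{\sigma,r}$ have symbol $\widehat\gamma(r\Pi_\sigma\xi)$, with $\gamma$ taken on $\sigma$. Then $A_{\sigma,r}|f|\lesssim\widetilde A_{\sigma,r}|f|$.

Fix a smooth radial $\phi$ equal to $1$ on $B(1)$ and supported in $B(2)$, and let $\Phi_w$ have symbol $\phi(w\xi)$. We put $\Phi_0=\mathrm{Id}$ and $\Phi_\infty=0$.

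The following fact is used twice. If $(S_b)$ are convolution operators whose kernels are uniformly bounded in $L^1$ and whose symbols have boundedly overlapping supports, then
\begin{equation}\label{e:lp}
\sum_b\|S_bf\|_p^p\lesssim\|f\|_p^p,\qquad2\le p<\infty.
\end{equation}
This follows by interpolation between $L^2$ and $L^\infty$.

\subsection{Bounded eccentricity}
Define
\[
\mathcal B_\Lambda f=\sup_{\sigma\in\Gr(d,n)}\ \sup_{r>0}\ \sup_{w\ge r/\Lambda}A_{\sigma,r}(\chi_w*|f|).
\]
Splitting a Schwartz kernel into dyadic shells shows that
\begin{equation}\label{e:smoothB}
|\widetilde A_{\sigma,r}\Phi_wf|\lesssim\mathcal B_\Lambda f\qquad\text{if }w\ge r/\Lambda.
\end{equation}

\begin{proposition}\label{p:allradii}
For $\Lambda\ge2$ and $k+1\le p<\infty$ we have $\|\mathcal B_\Lambda\|_{L^p}\lesssim(\log\Lambda)^{(k+1)/p}$.
\end{proposition}

\begin{proof}
The operator $\mathcal A f=\sup_\sigma\sup_{1\le r\le\Lambda^2}\widetilde A_{\sigma,r}(\chi*|f|)$ is dominated by $\mathcal N_{\Lambda^2}$, and it is bounded on $L^\infty$ uniformly in $\Lambda$. By Proposition \ref{p:sub} and interpolation, $\|\mathcal A\|_{L^p}\lesssim(\log\Lambda)^{(k+1)/p}$.

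Let $f\ge0$. Since $\chi\lesssim\sum_{i\ge0}2^{-i}\gamma_{2^i}$, it suffices to bound $\widetilde A_{\sigma,r}(\gamma_w*f)$ for $w\ge r/\Lambda$. For $w\ge r$ this is $\lesssim\M f$. For $w\le r$ we have $|\widetilde A_{\sigma,r}(\gamma_w*\Phi_rf)|\lesssim\M f$. It remains to treat
\[
F=\gamma_w*(f-\Phi_rf),\qquad r/\Lambda\le w\le r.
\]

Suppose that $\Lambda^b\le r<\Lambda^{b+1}$ with $b\in\mathbb Z$. Then $\widehat F$ is supported in $\{\Lambda^{-b-1}\le|\xi|\le\Lambda^{1-b}\}$. So $F$ does not change if $f$ is replaced by $f_b=(\Phi_{\Lambda^{b-1}}-\Phi_{2\Lambda^{b+1}})f$, and hence $|F|\lesssim\M f_b$. Also $F=\Phi_{\Lambda^{b-1}}F$, which gives
\[
|F|\lesssim\chi_{\Lambda^{b-1}}*\M f_b.
\]
Therefore the supremum of $|\widetilde A_{\sigma,r}F|$ over $\sigma$, $w$ and these $r$ is dominated by a dilate of $\mathcal A$ applied to $\M f_b$. We replace the supremum over $b$ by an $\ell^p$ sum and use \eqref{e:lp}.
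\end{proof}

\subsection{Planks near a fixed subspace}
Fix $c\in\Gr(d,n)$ and write $x=(x',x'')\in c\oplus c^\perp$. For $r,w>0$ and a linear map $E:c\to c^\perp$, let
\[
P(r,w,E)=\{x:\ |x'|\le r,\ |x''-Ex'|\le w\}.
\]
Let $\mathcal P^c_\Lambda f(x)$ be the supremum of the averages of $|f|$ over $x+P(r,w,E)$, taken over all $r,w,E$ with $r\|E\|\le\Lambda w$. The ratio $w/r$ is unrestricted.

If $\dist(\sigma,c)\le\frac12$, then $\sigma$ is the graph of a map $E$ with $\|E\|\le2\dist(\sigma,c)$. Dyadic decomposition of the kernel then gives
\begin{equation}\label{e:smoothP}
|\widetilde A_{\sigma,r}\Phi_wf|\lesssim\mathcal P^c_{2\Lambda}f\qquad\text{if }w>0\text{ and }w\ge r\dist(\sigma,c)/\Lambda.
\end{equation}

\begin{proposition}\label{p:planks}
For $\Lambda\ge2$ and $k+1\le p<\infty$ we have $\|\mathcal P^c_\Lambda\|_{L^p}\lesssim\log\Lambda$.
\end{proposition}

\begin{proof}
Primes and double primes indicate operators acting in $x'$ and in $x''$. Let $f\ge0$. The average over a plank is dominated by
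\[
Kf(x)=\int_c\gamma_r(t)\,(\gamma''_w*f)(x'+t,x''+Et)\dd t.
\]
The symbol of $K$ is supported where $|\xi''|\le1/w$ and $|\xi'|\le2\Lambda/r$. We split
\[
K=K\Phi''_{\Lambda w}+K\Phi'_r(1-\Phi''_{\Lambda w})+K(1-\Phi'_r)(1-\Phi''_{\Lambda w}).
\]

\emph{First term.} Since $|Et|\le\Lambda w|t|/r$, this term is $\lesssim\M'\M''f$.

\emph{Second term.} We have $|(1-\Phi''_{\Lambda w})f|\lesssim h:=f+\M''f$. Moreover, for any $H$,
\[
|\Phi'_rH(x'+t,\cdot)|\lesssim(1+|t|/r)^{d+1}\M'H(x',\cdot).
\]
So the second term is at most a constant times
\[
\int_c\gamma_r(t)\,(1+|t|/r)^{d+1}\,(\chi''_w*\M'h)(x',x''+Et)\dd t.
\]
Use polar coordinates in $t$. The part $|t|\le2^ir$ of a ray is mapped by $E$ to a segment of length at most $2^i\Lambda w$. Hence the integral is $\lesssim\sum_{i\ge0}2^{-i}\mathcal B''_{2^i\Lambda}\M'h$, where $\mathcal B''$ is the operator of Proposition \ref{p:allradii} for lines in $c^\perp\cong\R^k$. If $k\ge2$, that proposition applies because $p\ge k$. If $k=1$, then $\mathcal B''\lesssim\M''\M''$. In either case the $L^p$ norm is $\lesssim\log\Lambda\,\|f\|_p$.

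\emph{Third term.} Its symbol is supported where
\[
1/r\le|\xi'|\le2\Lambda/r,\qquad1/(\Lambda w)\le|\xi''|\le1/w.
\]
Suppose that $\Lambda^b\le r<\Lambda^{b+1}$ and $\Lambda^{e}\le w<\Lambda^{e+1}$, with $b,e\in\mathbb Z$. We may then replace $f$ by
\[
f_{b,e}=(\Phi'_{\Lambda^{b-2}}-\Phi'_{2\Lambda^{b+1}})(\Phi''_{\Lambda^{e}}-\Phi''_{2\Lambda^{e+2}})f.
\]
The third term is thus $\lesssim Kh_{b,e}$, where $h_{b,e}=(1+\M')(1+\M'')|f_{b,e}|$.

Make the change of variables $(x',x'')\mapsto(\Lambda^{-b}x',\Lambda^{-e-2}x'')$. Afterwards $1\le r<\Lambda$, $\Lambda^{-2}\le w<\Lambda^{-1}$ and $\|E\|\le1$. The plank is now comparable to the $w$-neighborhood of a ball of radius $r$ in the graph of $E$, so that $K\lesssim\mathcal B_{\Lambda^3}$. By Proposition \ref{p:allradii}, the supremum over all planks belonging to the pair $(b,e)$ has norm $\lesssim\log\Lambda\,\|f_{b,e}\|_p$. We take the $\ell^p$ sum over $(b,e)$ and use \eqref{e:lp}.
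\end{proof}

\section{Finite sets of subspaces}\label{s:finite}

Throughout this section $\M_\sigma=\M_{\{\sigma\}}$. By Fubini's theorem it is bounded on $L^p$ for $p>1$.

\subsection{Proof of \eqref{e:mainB}}
Write $\widetilde A_{\sigma,r}=\widetilde A_{\sigma,r}\Phi_{\kappa r}+\widetilde A_{\sigma,r}(1-\Phi_{\kappa r})$. By \eqref{e:smoothB} and Proposition \ref{p:allradii}, the first part contributes $(\log(1/\kappa))^{(k+1)/p}$.

The symbol of the second part is supported in the cone $\{|\Pi_\sigma\xi|\le\kappa|\xi|\}$. Let $f_\sigma$ be the Fourier restriction of $f$ to this cone. Then
\[
\Big\|\sup_{\sigma\in\Sigma,\,r>0}|\widetilde A_{\sigma,r}(1-\Phi_{\kappa r})f|\Big\|_2^2
\lesssim\sum_{\sigma\in\Sigma}\|\M_\sigma\M f_\sigma\|_2^2\lesssim\omega_\Sigma(\kappa)\|f\|_2^2.
\]
This maximal operator is also bounded on $L^\infty$, uniformly in $\Sigma$ and $\kappa$. Interpolation gives the term $\omega_\Sigma(\kappa)^{1/p}$. \qed

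\subsection{Proof of \eqref{e:mainA}}
After splitting $\Sigma$ into $O(1)$ parts, we may assume that it has diameter at most $\frac1{10}$ and at least two elements. Put
\[
I=\lfloor\log_2N\rfloor,\qquad\Theta=100/\kappa,\qquad\Lambda=\Theta^{2I+1}.
\]

\emph{Step 1: gaps.} For $\sigma\in\Sigma$ and $0\le i\le I$, let $\alpha_i(\sigma)$ be the least $\alpha\ge0$ such that at least $2^i$ elements of $\Sigma$ lie within distance $\alpha$ of $\sigma$. Each $\alpha_i$ is $1$-Lipschitz, and $\alpha_0=0$. Set $\alpha_{I+1}=\infty$.

Call $i$ a \emph{gap} of $\sigma$ if $\alpha_{i+1}(\sigma)\ge\Theta^2\alpha_i(\sigma)$. Both $0$ and $I$ are gaps. For a gap $i$, put $w_i=\alpha_{i+1}(\sigma)/\Theta$. Put also $w_i^-=w_{i'}$, where $i'$ is the preceding gap, with $w_0^-=0$. No index strictly between $i'$ and $i$ is a gap, so
\begin{equation}\label{e:widths}
\alpha_i(\sigma)/\Lambda\le w_i^-\le w_i.
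\end{equation}
By telescoping,
\[
\widetilde A_{\sigma,r}=\sum_{i\text{ gap of }\sigma}D^i_{\sigma,r},\qquad
D^i_{\sigma,r}=\widetilde A_{\sigma,r}\big(\Phi_{w_i^-r}-\Phi_{w_ir}\big).
\]
Fix $i$, and let $\Sigma_i$ be the set of those $\sigma$ for which $i$ is a gap. There are $I+1$ values of $i$, and $\log\Lambda\simeq\log N\log(1/\kappa)$. It therefore suffices to prove
\begin{equation}\label{e:onegap}
\Big\|\sup_{\sigma\in\Sigma_i}\sup_{r>0}|D^i_{\sigma,r}f|\Big\|_p\lesssim\log\Lambda\,\log N\ \omega^*_\Sigma(\kappa)^{1/p}\|f\|_p.
\end{equation}

\emph{Step 2: centers.} Let $S(\sigma)$ be the set of elements of $\Sigma$ within distance $\alpha_i(\sigma)$ of $\sigma$. Go through $\Sigma_i$ in order of increasing $\alpha_i$. Declare $c$ a \emph{center} if $S(c)$ is disjoint from $S(c')$ for all earlier centers $c'$. Every $\sigma\in\Sigma_i$ can then be attached to a center $c$ with
\begin{equation}\label{e:attach}
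\dist(\sigma,c)\le2\alpha_i(\sigma).
\end{equation}
By \eqref{e:widths}, \eqref{e:attach} and \eqref{e:smoothP}, for every function $F$ and every $\sigma$ attached to $c$,
\begin{equation}\label{e:group}
|D^i_{\sigma,r}F|\lesssim\mathcal P^c_{4\Lambda}F+\M_cF.
\end{equation}
The last term accounts for $w_0^-=0$, in which case $\sigma=c$.

If $i=I$ there is only one center, because $2^I>N/2$. Then \eqref{e:onegap} follows from Proposition \ref{p:planks}. From now on let $i<I$.

Distinct centers satisfy
\begin{equation}\label{e:sep}
\dist(c,c')\ge\tfrac14\alpha_{i+1}(c).
\end{equation}
Indeed, if this failed we would have $\alpha_i(c')\le\Theta^{-2}\alpha_{i+1}(c')\le\frac54\Theta^{-2}\alpha_{i+1}(c)$. The disjoint sets $S(c)$ and $S(c')$ would then put $2^{i+1}$ elements within distance $\frac12\alpha_{i+1}(c)$ of $c$. This contradicts the definition of $\alpha_{i+1}(c)$, which is positive.

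\emph{Step 3: cones.} On the support of the symbol of $D^i_{\sigma,r}$ we have $|\Pi_\sigma\xi|\le1/r\le w_i|\xi|$. Let $\sigma$ be attached to $c$. From \eqref{e:attach} and the gap condition we get $\alpha_{i+1}(\sigma)\le2\alpha_{i+1}(c)$. Hence, on this support,
\[
|\Pi_c\xi|\le\big(w_i+2\alpha_i(\sigma)\big)|\xi|\le\beta_c|\xi|,\qquad\beta_c:=4\alpha_{i+1}(c)/\Theta<\tfrac1{100}.
\]
Fix a smooth function $\theta$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Let $\Gamma_c$ have symbol
\[
\theta\big(|\Pi_c\xi|\big/(\beta_c|\Pi_{c^\perp}\xi|)\big).
\]
Then $D^i_{\sigma,r}=D^i_{\sigma,r}\Gamma_c$ for every $\sigma$ attached to $c$.

By \eqref{e:sep}, a frequency $\xi$ in the support of the symbol of $\Gamma_c$ satisfies
\[
|\Pi_c\xi|\le3\beta_c|\xi|\le\kappa\dist(c,c')\,|\xi|\qquad\text{for every other center }c'.
\]
Comparing with \eqref{e:relative}, each $\xi\ne0$ lies in at most $\omega^*_\Sigma(\kappa)$ of these supports. So the map $f\mapsto(\Gamma_cf)_c$ has norm $\lesssim\omega^*_\Sigma(\kappa)^{1/2}$ from $L^2$ to $\ell^2(L^2)$.

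After a linear change of variables, $\Gamma_c$ is one fixed smooth homogeneous multiplier. Thus $\|\Gamma_c\|_{L^q}\lesssim q$ for $q\ge2$, and the same map has norm $\lesssim qN^{1/q}$ from $L^q$ to $\ell^q(L^q)$. Taking $q=p+\log N$ and interpolating,
\[
\Big(\sum_c\|\Gamma_cf\|_p^p\Big)^{1/p}\lesssim\log N\ \omega^*_\Sigma(\kappa)^{1/p}\|f\|_p.
\]
Apply \eqref{e:group} with $F=\Gamma_cf$, replace the supremum over centers by an $\ell^p$ sum, and use Proposition \ref{p:planks}. This proves \eqref{e:onegap}. \qed

\subsection{Singular integrals}
To complete the proof of Theorem \ref{t:main} we show that
\begin{equation}\label{e:compare}
\|T^\star_{\Sigma,\mathbf m}\|_{L^p}\lesssim\log N\,\|\M_\Sigma\|_{L^p}.
\end{equation}
Both steps are known. The first is taken from \cite[\S3]{BDPR} and the second from \cite{DDP}.

Identify each $\sigma$ isometrically with $\R^d$, and let $s=\dim\mathrm{SO}(d)$. By the embedding $W^{s,1}(\mathrm{SO}(d))\subset L^\infty$, the supremum over $Q$ is dominated by the integral over $Q$ of finitely many derivatives in $Q$, of order at most $s$. Each such derivative of $m_\sigma\circ Q$ satisfies the Mihlin condition up to order $d+2$. By Minkowski's inequality it is enough to bound $\max_{\sigma\in\Sigma}|T_\sigma f|$, where $T_\sigma$ acts on the cosets of $\sigma$ as a Calder\'on--Zygmund operator with uniform constants.

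Let $T^\sharp_\sigma$ be the maximal truncation of $T_\sigma$, so that $|T_\sigma f|\le T^\sharp_\sigma f+C|f|$ almost everywhere. The good-$\lambda$ inequality of Hunt and Buckley \cite{Hunt,Bu}, applied on each coset, states that
\[
|\{T^\sharp_\sigma f>3\lambda,\ \M_\sigma f\le\eps\lambda\}|\lesssim e^{-c/\eps}\,|\{T^\sharp_\sigma f>\lambda\}|,\qquad\lambda>0,\ 0<\eps<1.
\]
Summing over $\sigma$ and integrating in $\lambda$ gives
\[
\Big\|\max_{\sigma\in\Sigma}T^\sharp_\sigma f\Big\|_p^p\lesssim\eps^{-p}\|\M_\Sigma f\|_p^p+Ne^{-c/\eps}\|f\|_p^p.
\]
Choosing $\eps$ to be a small multiple of $1/\log N$ yields \eqref{e:compare}. \qed

\subsection{Proof of Corollary \ref{c:generic}}
Part (i) follows from \eqref{e:mainB} and \eqref{e:compare} with $\kappa=N^{-a}$.

For (ii), suppose that $n$ subspaces $\sigma_1,\dots,\sigma_n$ satisfy $|\Pi_{\sigma_i}\xi|\le\kappa$ for one unit vector $\xi$. Then $|\det(v_1,\dots,v_n)|\lesssim\kappa$ for all unit vectors $v_i\in\sigma_i$.

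Let the $\sigma_i$ be independent and Haar distributed, and choose each $v_i$ uniformly on the unit sphere of $\sigma_i$. The $v_i$ are then independent and uniform on the sphere of $\R^n$. The modulus of their determinant is the product of the distances from $v_i$ to the span of $v_1,\dots,v_{i-1}$, and these distances are independent. The last is at most $s$ with probability $O(s)$, and the others have integrable reciprocals. So the event above has probability $O(\kappa)$.

The random subspaces in (ii) have densities $O(N^{bdk})$ with respect to Haar measure. A union bound over $n$-tuples shows that $\omega_\Sigma(\kappa)\ge n$ has probability $O(N^{n+nbdk}\kappa)$. We take $a=n+nbdk+1$ and $\kappa=N^{-a}$.

For (iii) we use the standard radial examples. Write $x=(y,y')\in\R^{k+1}\times\R^{d-1}$, and suppose that $\delta^{1/2}\le|y|\le\frac14$ and $|y'|\le1$. Choose $\sigma\in\Sigma$ within $\delta$ of $\R y\times\R^{d-1}$. For $f=(|y|+\delta)^{-1}\ind_{\{|y|\le1,\,|y'|\le4\}}$,
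\[
A_{\sigma,2|y|}f(x)\gtrsim\frac1{|y|}\int_0^{|y|}\frac{\dd s}{s+\delta}\gtrsim\frac{\log(1/\delta)}{|y|}.
\]
Hence $\|\M_\Sigma f\|_{k+1}\gtrsim\log(1/\delta)\|f\|_{k+1}$. For $f=\ind_{\{|y|\le2\delta,\,|y'|\le4\}}$ the same choice of $\sigma$ gives $\M_\Sigma f\gtrsim\delta$ on a set of measure comparable to $1$, while $\|f\|_p\simeq\delta^{(k+1)/p}$. \qed

\section{Complements}\label{s:compl}

\subsection{Averages over entire subspaces}
\begin{proof}[Proof of Theorem \ref{t:ergodic}]
The case $p=\infty$ is trivial. By monotone convergence we may assume that $\Sigma$ is finite and that $f\ge0$ is bounded. Denote the action by $(\tau_y)_{y\in\R^n}$.

The functions $\int f\circ\tau_{y}\,\chi_\eps(y)\dd y$ converge to $f$ in $L^p$ as $\eps\to0$. Since $\Sigma$ is finite, it suffices to prove the bound for them. Rescaling the action does not change the operators $\E_\sigma$, so we may take $\eps=1$. Call the resulting function $g$, and put
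\[
h_\Lambda=\max_{\sigma\in\Sigma}\int_{\sigma\cap B(\Lambda)}\frac{g\circ\tau_t}{(1+|t|)^d}\dd t.
\]

We use Calder\'on's transference argument. For fixed $x\in X$, the function $g_x(y)=g(\tau_yx)$ is slowly varying. Consequently, for $|y|\le R$,
\[
h_\Lambda(\tau_yx)\lesssim\mathcal N_\Lambda\big(g_x\ind_{B(R+\Lambda+1)}\big)(y).
\]
Integrate the $p$-th power over $y\in B(R)$ and $x\in X$, apply Proposition \ref{p:sub}, and let $R\to\infty$. This gives
\[
\|h_\Lambda\|_p\lesssim\log\Lambda\,\|f\|_p.
\]

The kernel $(1+|t|)^{-d}\ind_{B(\Lambda)}$ on $\sigma$ has mass comparable to $\log\Lambda$. Once normalized, it is a convex combination of ball averages, and the weight of any bounded set of radii tends to zero as $\Lambda\to\infty$. By the mean ergodic theorem, the normalized integrals converge in $L^p$ to $\E_\sigma g$. The theorem follows.
\end{proof}

\subsection{Band-limited functions and differentiation}
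\begin{proof}[Proof of Theorem \ref{t:band}]
(i) The point is that an annulus contains a full neighborhood of the origin in two transverse frequency variables. Write $x=(y,y',y'')\in\R^2\times\R^{d-1}\times\R^{k-1}$, which is possible with a nontrivial last factor because $k\ge2$.

By Besicovitch's construction \cite[Ch.~X]{Stein}, for every $K$ there are $\Lambda\geq1$ and rectangles $R_i\subset\R^2$ of size $1\times\Lambda$ with the following property. Their translates $\widetilde R_i$ by $2\Lambda$ along the long side satisfy $|\bigcup\widetilde R_i|\ge K|\bigcup R_i|$. In each dimension let $\varphi\ge0$ be a Schwartz function with $\varphi\ge1$ on $B(1)$ and Fourier support in $B(\frac1{10})$. Put
\[
f(x)=(\varphi*\ind_{\bigcup R_i})(y)\,\varphi(y'/\Lambda)\,\varphi(y'')\,e^{2\pi i\frac54y''_1}.
\]
Then $\widehat f$ is supported in the annulus, and $\|f\|_p^p\lesssim\Lambda^{d-1}|\bigcup R_i|$.

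Take $m=c\,\widehat\gamma(4\Lambda\,\cdot)$, which is normalized for a constant $c>0$ independent of $\Lambda$. Let $\sigma=\R v_i\times\R^{d-1}\times\{0\}$, where $v_i$ is the direction of $R_i$. The phase of $f$ is constant along $\sigma$, and the kernel of $T_{\sigma,m}$ is nonnegative. So $|T_{\sigma,m}f(x)|\gtrsim1$ whenever $y\in\widetilde R_i$, $|y'|\le\Lambda/2$ and $|y''|\le1$. Hence $C\gtrsim K^{1/p}$, and $K$ is arbitrary.

(ii) We may multiply $m$ by $\phi(\cdot/2)$. Decomposing the product into dyadic pieces, we find that its kernel on $\sigma$ is $\lesssim(1+|t|)^{-d}(1+|t|/\Lambda)^{-1}$. Also $|f|\lesssim\chi*|f|$, because $f$ is band-limited. Thus $|T_{\sigma,m}f|\lesssim\mathcal N_\Lambda f$, and Proposition \ref{p:sub} applies.

(iii) We have $|P_jf|\lesssim\chi_{2^{-j}}*|P_jf|$. By Proposition \ref{p:allradii},
\[
\Big\|\sup_{\sigma}\sup_{r\le1}A_{\sigma,r}|P_jf|\Big\|_p\lesssim(1+j)^{(k+1)/p}\|P_jf\|_p.
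\]
The partial sums of $\sum_jP_jf$ are continuous. So, for almost every $x$ and every $J$,
\[
\limsup_{r\to0}\ \sup_\sigma|A_{\sigma,r}f(x)-f(x)|\le2\sum_{j>J}\ \sup_\sigma\sup_{r\le1}A_{\sigma,r}|P_jf|(x).
\]
The right side tends to zero in $L^p$ as $J\to\infty$.
\end{proof}

\subsection{The remaining case}
Let $d=1$, and let $\Sigma$ be spanned by integer vectors of length at most $H\geq2$. Suppose that no hyperplane through the origin contains more than $s$ of the lines in $\Sigma$. Any $n$ independent vectors among them have, after normalization, a determinant of modulus at least $H^{-n}$. Hence $\omega_\Sigma(cH^{-n})\le s$ for a small dimensional constant $c$, and \eqref{e:mainB} gives
\[
\|\M_\Sigma\|_{L^n(\R^n)}\lesssim\log H+s^{1/n}.
\]
For the set of all such directions $s$ is a power of $H$, and this bound is far from the expected one. Theorem \ref{t:ergodic} shows that, for these same directions, averaging periodic functions over entire lines produces no growth at all. Combining that fact with the estimate for finite segments is the step still missing from the conjecture for arbitrary sets.

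\end{document}
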